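\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Periodic orbits and chaos are undecidable for polynomial flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of deciding, from its integer coefficients, whether a polynomial vector field has a periodic orbit. We show that no algorithm does this in $\mathbb{R}^3$, even if the degree is fixed and the field has only four equilibria, all hyperbolic. In fact, no algorithm distinguishes the fields whose only recurrent points are equilibria from those which have a horseshoe. Positivity of topological entropy is therefore undecidable in the lowest dimension in which it can occur. Both problems remain undecidable for fields pointing into the unit ball. We also construct a polynomial flow in $\mathbb{R}^3$ which simulates a universal machine step by step.
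\end{abstract}

\section{Introduction}

The second part of Hilbert's 16th problem concerns the periodic orbits of a system
\begin{equation}
x'=p(x), \label{ODE}
\end{equation}
where $p$ is a polynomial vector field in the plane (see \cite{Ily02} for its history). A recent preprint \cite{OAI26} asserts that the number of limit cycles is bounded in terms of the degree, but the bound is not effective and gives no way of finding the periodic orbits of a given system.

Gra\c{c}a and Zhong \cite{GZ22} studied this algorithmic side of the problem. They proved that the number of periodic orbits is computable for structurally stable systems on the disk. They also proved that it is not computable for polynomial systems whose coefficients are real numbers, known through approximations. This negative result rests on the impossibility of telling from approximations whether a coefficient is zero, so it does not apply when the coefficients are given exactly. The question for exact data goes back to Arnold \cite{Arn76}, who raised it for limit cycles in the plane and for the stability of equilibria. Hirsch \cite{Hir85} asked a similar question about chaos. We consider the following version.\bigskip

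\textbf{Problem.} Is there an algorithm which receives the integer coefficients of a polynomial map $p:\mathbb{R}^n\to\mathbb{R}^n$ and decides whether (\ref{ODE}) has a periodic orbit? Is there one which decides whether (\ref{ODE}) is chaotic?\bigskip

We show that both answers are negative already for $n=3$.\bigskip

\textbf{Theorem A.} Let $E$ be a recursively enumerable set of positive integers. There is a vector field $X_a$ on $\mathbb{R}^3$, with components in $\mathbb{Z}[a,x_1,x_2,x_3]$, such that for every integer $a\ge1$ the field $X_a$ has exactly four equilibria, all hyperbolic, and:
\begin{enumerate}
\item if $a\notin E$, then the equilibria are the only recurrent points of $X_a$;
\item if $a\in E$, then $X_a$ has a compact invariant set with positive topological entropy and infinitely many hyperbolic periodic orbits.
\end{enumerate}\bigskip

Take for $E$ the halting set. It follows that, for some fixed degree, none of the following properties of an integer polynomial vector field in $\mathbb{R}^3$ is decidable: having a periodic orbit, having a hyperbolic periodic orbit, having finitely many periodic orbits, and having a compact invariant set with positive entropy. Adding equations $x_j'=-x_j$ gives the same conclusion in every dimension $n\geq3$. For entropy the dimension is optimal, since flows on surfaces have zero entropy \cite{You77}. For periodic orbits only $n=2$ is left, and we do not settle that case.

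The phenomenon persists in the compact setting used in \cite{GZ22}.\bigskip

\textbf{Theorem B.} Let $E$ be as above. There is a computable sequence $(Y_a)_{a\ge1}$ of integer polynomial vector fields of bounded degree which point inwards on the boundary of the closed unit ball of $\mathbb{R}^3$, have exactly four equilibria in this ball, and satisfy there statements 1 and 2 of Theorem A.\bigskip

A related problem is to find the smallest dimension in which a single polynomial system can carry out arbitrary computations. We show that three dimensions suffice.\bigskip

\textbf{Theorem C.} Let $E$ be as above. There are an integer polynomial vector field $X$ on $\mathbb{R}^3$, a bounded open semialgebraic set $U$, and a computable sequence of points $p_a\in\mathbb{Q}^3$, such that the forward orbit of $p_a$ meets $U$ if and only if $a\in E$. A Poincar\'e map of $X$ performs one step of a counter machine at each return.\bigskip

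Earlier results of this kind require either higher dimension or non-polynomial systems. Polynomial systems simulate Turing machines in sufficiently high dimension \cite{GCB08}, and also on a sphere of dimension 17 \cite{CMP22}. Korda \cite{Kor26} recently proved that Lyapunov stability of rational polynomial systems is undecidable, with five as the smallest dimension reached; see \cite{SLL26} for global asymptotic stability. In low dimension, simulations are known for piecewise smooth, smooth or analytic systems \cite{Moo90,CMPP21,GZ23}, and chaos is undecidable for systems defined by elementary functions \cite{dCD91}. To our knowledge, no such undecidability result was known for integer polynomial systems in dimension three.

Several of our ingredients are borrowed. The detection of integers by sines, and the packing of several unknowns into one real variable, are due to Richardson \cite{Ric68} (see also \cite{Lac03}). Koiran and Moore \cite{KM99} simulated counter machines by analytic maps of one variable. The use of a clock to iterate a map with a flow goes back to Branicky \cite{Bra95}. Poisson kernels are used to sample a function along a closed orbit in \cite{GPT08,Lun26}. The new difficulty is that, once a clock and a register are provided, only one dimension is left, whereas a polynomial oscillator normally takes two. We use a single angle, which is wound up, read and unwound many times during each turn of the clock.

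The paper is organized as follows. Section \ref{Sec:Background} recalls the results we need from computability theory and dynamics, and Section \ref{Sec:Coordinates} introduces the coordinates and pulses used in all the constructions. Theorem C is proved in Section \ref{Sec:ThmC}. Section \ref{Sec:Outline} outlines the proof of Theorem A, whose technical parts occupy Sections \ref{Sec:Diophantine}--\ref{Sec:Poincare}. The proofs of Theorems A and B are completed in Section \ref{Sec:Final}. Section \ref{Sec:Hilbert} returns to Hilbert's 16th problem, and the conclusion lists some open questions.

\section{Background on computability and dynamics\label{Sec:Background}}

\textbf{Computability.} A set of positive integers is recursively enumerable (r.e.) if it is the set of inputs on which some Turing machine halts. There are r.e.\ sets for which membership is undecidable. We use two descriptions of r.e.\ sets. The first is the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat93}.

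\begin{theorem}\label{Th:DPRM}
For every r.e.\ set $E$ there is $D\in\mathbb{Z}[a,y_1,\dots,y_m]$, with $m\ge1$, such that $a\in E$ if and only if $D(a,y)=0$ for some $y\in\mathbb{Z}^m$.
\end{theorem}

The second uses Conway's programs \cite{Con87}. A \emph{program} is a finite list of positive rationals. For a positive integer $n$, let $\rho(n)$ be the first number of the list whose product with $n$ is an integer, and let $\rho(n)=1$ if there is none. One step of the program is the map $n\mapsto\rho(n)n$.

\begin{theorem}\label{Th:Conway}
For every r.e.\ set $E$ there are a program with odd numerators and denominators, and an odd integer $n_*$, such that the run starting from $3^an_*$ reaches $1$ if and only if $a\in E$.
\end{theorem}

This is the usual translation of a counter machine \cite{Min67,Con87}. States and counters are assigned distinct primes, which we take to be odd, and the machine empties its counters and erases its state when it halts.\medskip

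\textbf{Dynamics.} A point is \emph{recurrent} if it lies in its own $\omega$-limit set. If all recurrent points are equilibria, then every compact invariant set has zero entropy, by the Poincar\'e recurrence theorem and the variational principle. Multiplying a vector field by a positive smooth function preserves its oriented orbits, the hyperbolicity of equilibria and periodic orbits, and the positivity of entropy on compact invariant sets without equilibria. We do this freely. We also use a theorem of Katok \cite{Kat80} (see \cite{Gel16} for the localization).

\begin{theorem}\label{Th:Katok}
Let $f$ be a smooth diffeomorphism of a compact surface, and let $K$ be a compact invariant set on which $f$ has positive entropy. Then every neighborhood of $K$ contains a hyperbolic horseshoe, and hence infinitely many hyperbolic periodic orbits.
\end{theorem}

\section{Toroidal coordinates and pulses\label{Sec:Coordinates}}

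\subsection{Coordinates}

Let $Z$ be the $x_3$-axis, let $\Gamma$ be the unit circle in the plane $x_3=0$, and let $\Omega=\mathbb{R}^3\setminus(Z\cup\Gamma)$. Outside $Z$ write $x_1+ix_2=\sqrt u\,e^{i\theta}$ and put
\[
v=u-\frac1u,\qquad z=x_3,\qquad z+iv=Re^{it},\qquad h=1+R^2,\qquad \varphi=2\theta .
\]
Then $(v,z,\theta)$ are analytic coordinates on $\mathbb{R}^3\setminus Z$, in which $\Gamma=\{v=z=0\}$. Likewise $(t,h,\theta)\in S^1\times(1,\infty)\times S^1$ are analytic coordinates on $\Omega$. The level sets of $h$ are nested tori around $\Gamma$. We think of $t$ as a clock, of $h$ as a register and of $\varphi$ as a dial.

The functions $v$, $h$, $\cos\varphi$, $\sin\varphi$, $\cos 2t$ and $\sin2t$ are rational in $x_1,x_2,x_3$. So are the vector fields
\[
\partial_t=z\partial_v-v\partial_z,\qquad V=v\partial_v+z\partial_z=2R^2\partial_h,\qquad \partial_\varphi=\tfrac12(x_1\partial_2-x_2\partial_1).
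\]
Indeed, with $W_0=(x_1\partial_1+x_2\partial_2)/(2u^2+2)$ we have $\partial_v=uW_0$, whence
\begin{equation}
u\,\partial_t=u^2x_3W_0+(1-u^2)\partial_3,\qquad V=(u^2-1)W_0+x_3\partial_3 . \label{Eq:fields}
\end{equation}

Call a function \emph{regular} if it is a quotient of integer polynomials whose denominator is positive on all of $\mathbb{R}^3$. The numerator, but not the denominator, may also involve a parameter $a$. Regular functions form a ring. It contains
\[
\frac1h=\frac{u^2}{(u^2-1)^2+u^2(1+x_3^2)}\qquad\text{and}\qquad\frac{\sin\varphi}{h}=\frac{2x_1x_2u}{(u^2-1)^2+u^2(1+x_3^2)} .
\]
The next lemma is immediate from (\ref{Eq:fields}).

\begin{lemma}\label{Lem:regular}
If $\alpha$ and $\beta$ are regular, then $u(\partial_t+\alpha V+\beta\partial_\varphi)$ extends to $\mathbb{R}^3$, equals $\partial_3$ on $Z$, and becomes an integer polynomial vector field after multiplication by a positive polynomial.
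\end{lemma}

\subsection{Pulses}

Fix an integer $N\ge1$. For an angle $c$ with rational sine and cosine, let
\[
\ell=v\cos c-z\sin c=R\sin(t-c),\qquad \ell^*=z\cos c+v\sin c=R\cos(t-c),
\]
and define the \emph{pulse}
\[
k_c=\frac{h^NR^2}{(\ell^*)^2+h^{2N}\ell^2+h^{-N}} .
\]
It is a rational function, is $\pi$-periodic in $t$, is positive on $\Omega$ and vanishes on $\Gamma$.

\begin{lemma}\label{Lem:pulse}
For $h\ge2$ the following hold.
\begin{enumerate}
\item[(a)] The integral of $k_c(\cdot,h)$ over a period is $\pi+O(h^{-N})$.
\item[(b)] $k_c\le h^{-N}/\sin^2(t-c)$.
\item[(c)] If $|h'-h|\le1$, then $k_c(t,h')=k_c(t,h)\,(1+O(|h'-h|/h))$.
\end{enumerate}
Moreover, if $\cos c\neq0$, then $h^Nk_c$ and $h^Nk_c/R^2$ are regular.
\end{lemma}

\begin{proof}
With $\lambda=h^N$ and $h\geq2$,
\[
k_c=\frac{\lambda}{\cos^2(t-c)+\lambda^2\sin^2(t-c)}\,(1+O(\lambda^{-1})).
\]
The fraction is the $t$-derivative of $\arctan(\lambda\tan(t-c))$, which gives (a). Part (b) is clear. For (c), the numerator of $k_c$ and each term of its denominator have logarithmic $h$-derivative $O(1/h)$. Finally,
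\[
\frac{h^Nk_c}{R^2}=\frac{u^2}{h^{-2N}(u\ell^*)^2+(u\ell)^2+u^2h^{-3N}} .
\]
Here $u\ell$, $u\ell^*$ and $u^2R^2$ are polynomials. The denominator is regular. It is positive outside $Z$, and equals $\cos^2c$ on $Z$.
\end{proof}

The dial will be reset to zero by means of the following estimate.

\begin{lemma}\label{Lem:reset}
For each $\gamma\in(0,\pi/2)$ there is $c_\gamma>0$ with the following property. Suppose that $\varphi'=-A(t)\sin\varphi+e(t)$ on a compact interval, with $A\ge0$ and $\int|e|<\gamma$, and that initially $|\varphi|\le\pi-2\gamma$. Then at the end of the interval $|\varphi|\le\pi\exp(-c_\gamma\int A)+\int|e|$.
\end{lemma}

\begin{proof}
As long as $|\varphi|\le\pi-\gamma$, we have $|\varphi|'\le-c_\gamma A|\varphi|+|e|$ almost everywhere. This keeps $|\varphi|$ below $\pi-\gamma$, and the bound follows by integration.
\end{proof}

\section{Proof of Theorem C\label{Sec:ThmC}}

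Take the program given by Theorem \ref{Th:Conway}, and let $q$ be the least common multiple of its denominators. Then $q$ is odd and $\rho(n)$ depends only on $\gcd(n,q)$. We store $n$ in the register, turn the dial to
\[
\varphi_n=\frac{2\pi n}{q}+\frac\pi2,
\]
read $\rho(n)$ from the dial, multiply, and reset the dial.

The number $e^{i\varphi_n}$ is a root of unity of order $4d$, where $d=q/\gcd(n,q)$. For $d\mid q$, let $m_d$ be the minimal polynomial of $\cos(2\pi/4d)$ over $\mathbb{Q}$. The polynomials $m_d$ and $x-1$ are pairwise coprime. By the Chinese remainder theorem there is $P\in\mathbb{Q}[\cos\varphi]$ such that
\begin{equation}
P(\varphi)=\rho(n)+O(|\varphi-\varphi_n|^4)\quad\text{for every }n,\qquad P(\varphi)=1+O(\varphi^4). \label{Eq:P}
\end{equation}
After adding a large multiple of $((x-1)\prod_d m_d)^4$, evaluated at $x=\cos\varphi$, we may assume that $P>0$ everywhere. Choose a rational $c_0$ with
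\begin{equation}
|1-8\pi c_0|\,\max_n\rho(n)^{3/2}\le\tfrac12, \label{Eq:c0}
\end{equation}
and put $Q=-c_0P\sin4q\varphi$. This term will correct the errors in the register. Let $s=\sin^2t$ and $I=(h-sQ)/(1-s+sP)$. Using pulses with $N=6$, consider the system
\begin{equation}
\begin{aligned}
\frac{dh}{dt}&=\big((P-1)I+Q\big)\sin2t,\\
\frac{d\varphi}{dt}&=\Big(\frac{2h}{q}+\frac12\Big)k_0-h\,k_{\pi/2}\sin\varphi .
\end{aligned} \label{Eq:sim}
\end{equation}
It defines a rational vector field without poles in $\Omega$. Multiplying by the square of a common denominator with no zeros in $\Omega$, we get an integer polynomial field $X$ with the same oriented orbits there. The first equation is chosen so that
\begin{equation}
h=(1-s)I+s(PI+Q),\qquad \frac{dI}{dt}=\frac{\partial I}{\partial\varphi}\,\frac{d\varphi}{dt},\qquad\frac{\partial I}{\partial\varphi}=O(h). \label{Eq:I}
\end{equation}
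On the section $t\equiv-\pi/4\pmod\pi$, consider the sets
\[
K_n=\{|h-n|\le n^{-1/2},\ \operatorname{dist}(\varphi,2\pi\mathbb{Z})\le n^{-2}\}.
\]

\begin{lemma}\label{Lem:step}
For all large $n$, the Poincar\'e map of the section sends $K_n$ into $K_{\rho(n)n}$. In the meantime $h\ge\min(n,\rho(n)n)-1$.
\end{lemma}

\begin{proof}
Start at $t=-\pi/4$ with $h=n+\xi$, where $|\xi|\le n^{-1/2}$. Write $\rho=\rho(n)$ and $\tau=n^{-2}$, and compute $\varphi$ modulo $2\pi$. Since $dh/dt=O(h|\sin2t|)$, the register remains comparable to $n$ up to $t=3\pi/4$. It changes by only $O(n\tau^2)=O(n^{-3})$ on each of the windows $|t|\le\tau$ and $|t-\pi/2|\le\tau$. By Lemma \ref{Lem:pulse}(b), each of the two terms of $d\varphi/dt$ contributes $O(n\cdot n^{-6}/\tau)=O(n^{-3})$ outside its own window. We follow the orbit through five intervals.

\begin{enumerate}
\item On $[-\pi/4,-\tau]$ we have $\varphi=O(n^{-2})$. Hence $(P-1)I+Q=O(n^{-2})$, and $h$ changes by $O(n^{-2})$.

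\item On $[-\tau,\tau]$ the integral of $k_0$ along the orbit is $\pi+O(n^{-4})$, by Lemma \ref{Lem:pulse}. At the end,
\[
h=n+\xi+O(n^{-2}),\qquad \varphi=\varphi_n+2\pi\xi/q+O(n^{-2}).
\]

\item On $[\tau,\pi/2-\tau]$ the dial has total variation $O(n^{-3})$. By (\ref{Eq:I}) we have $I=n+\xi+O(n^{-2})$ throughout. By (\ref{Eq:P}) we have $P=\rho+O(n^{-2})$. Since $4q\varphi_n\in2\pi\mathbb{Z}$, we also have $\sin4q\varphi=8\pi\xi+O(n^{-3/2})$. So at the end
\begin{equation}
h=PI+Q+O(n^{-3})=\rho n+\rho(1-8\pi c_0)\xi+O(n^{-1}). \label{Eq:newh}
\end{equation}

\item The angle $\varphi_n$ is at distance at least $\pi/2q$ from $\pi$. On $[\pi/2-\tau,\pi/2+\tau]$ we have $\int hk_{\pi/2}\ge\mathrm{const}\cdot n$. Lemma \ref{Lem:reset} gives $\varphi=O(n^{-3})$ at the end.

\item On $[\pi/2+\tau,3\pi/4]$ we argue as in the first interval. We find that $\varphi=O(n^{-3})$ and that $h$ changes by $O(n^{-3})$.
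\end{enumerate}

Thus (\ref{Eq:newh}) still holds at $t=3\pi/4$. By (\ref{Eq:c0}), $|h-\rho n|\le\frac12(\rho n)^{-1/2}+O(n^{-1})$, so the orbit is in $K_{\rho n}$. The register changes appreciably only in the third interval. There (\ref{Eq:I}) expresses it as a convex combination of $n+o(1)$ and $\rho n+o(1)$, which proves the last assertion.
\end{proof}

Choose a prime $M\nmid q$ such that Lemma \ref{Lem:step} holds for $n\ge M$. Then $\rho(Mn)=\rho(n)$. If $n_0,n_1,\dots$ is a run of the program, an orbit starting in $K_{Mn_0}$ therefore visits $K_{Mn_1},K_{Mn_2},\dots$ in turn.

Let $U=\{h<2M\}$, a bounded open semialgebraic set, and let $n_0=3^an_*$. If $a\in E$, the orbit reaches $K_M\subset U$. If $a\notin E$, all $n_j$ are odd and different from $1$, so $h\ge3M-1$ forever and the orbit misses $U$. Finally, take $p_a=(r,0,r^{-2}-r^2)$, where $r>1$ is a rational number chosen so that $1+2(r^2-r^{-2})^2$ is within $(Mn_0)^{-1/2}$ of $Mn_0$. Then $p_a\in K_{Mn_0}$, and Theorem C is proved.

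\section{Outline of the proof of Theorem A\label{Sec:Outline}}

A simulation such as (\ref{Eq:sim}) does not suffice for Theorem A. It controls only the orbits which encode a computation, and the other orbits may well be periodic. We need a system in which every orbit is under control.

We therefore let the register increase slowly, at a rate governed by a function $\Phi(a,h)$. This function is positive for large $h$ if $a\notin E$, and has arbitrarily large zeros if $a\in E$. It is constructed in Section \ref{Sec:Diophantine} as a finite sum of terms $r(h)\sin\pi g(h)$, where $r$ and $g$ are Laurent polynomials.

Each such term is produced by three pulses. The first turns the dial by $\pi g(h)$, the second gives the register a tiny kick proportional to $r(h)\sin\varphi$, and the third turns the dial back. Three further pulses add a bounded, very rapidly oscillating term and reset the dial. This term cannot stop the drift where $\Phi\ge1$, but it creates a horseshoe near each large zero of $\Phi$. The field is defined in Section \ref{Sec:Construction}, and its Poincar\'e map is computed in Section \ref{Sec:Poincare}.

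From now on, the constants implied by $O(\cdot)$ do not depend on $a$. Derivatives of functions of $(a,h)$ are taken with respect to $h$.

\section{Encoding a Diophantine equation in one variable\label{Sec:Diophantine}}

Let $\mathcal{R}$ be the set of finite sums $\sum_l r_l\sin\pi g_l$, with $r_l\in\mathbb{Q}[a,h,h^{-1}]$ and $g_l\in\mathbb{Q}[h,h^{-1}]$. Since $\cos\pi g=\sin\pi(g+\frac12)$, this set is a ring containing $\mathbb{Q}[a,h,h^{-1}]$.

\begin{proposition}\label{Prop:Phi}
For every r.e.\ set $E$ there are $\Phi\in\mathcal{R}$ and a constant $C_1$ such that:
\begin{enumerate}
\item if $a\notin E$, then $\Phi(a,h)\ge1$ for all real $h\ge C_1a$;
\item if $a\in E$, then $\Phi(a,\cdot)$ has arbitrarily large zeros.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $D$ from Theorem \ref{Th:DPRM} and put
\[
\tilde D(a,n_0,\dots,n_m)=D(a,\,n_1-n_0^2,\,\dots,\,n_m-n_{m-1}^2).
\]
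We shall substitute for $n_j$ the integer nearest to $h^{2^j}$. To avoid dividing by $\pi$, use the polynomial $D^*(a,w,\nu)=w^e\tilde D(a,\nu/w)$, where $e\ge\max(1,\deg\tilde D)$.

For an integer $J$ to be chosen, let $T$ be the Taylor polynomial of $\arcsin$ of degree $2J-1$. Define the following elements of $\mathcal{R}$:
\begin{gather*}
\varpi=h^J\sin(2\pi h^{-J}),\qquad \nu_j=\varpi h^{2^j}-T(\sin2\pi h^{2^j})\quad(0\le j\le m),\\
W=D^*(a,\varpi,\nu_0,\dots,\nu_m),\qquad F=h\sum_{j=0}^m\sin^2\pi h^{2^j},\qquad \Phi=W^2+F-1 .
\end{gather*}

Suppose that $h\ge a$ is large and $F(h)\le2$. Write $h^{2^j}=n_j+\xi_j$, with $n_j$ the nearest integer. Then $|\xi_j|\le h^{-1/2}$, so $T(\sin2\pi\xi_j)=2\pi\xi_j+O(h^{-J})$. Since $\varpi=2\pi+O(h^{-2J})$, we get $\nu_j=2\pi n_j+O(h^{2^m-J})$. On the relevant range the gradient of $D^*$ is bounded by a power of $h$ whose exponent does not depend on $J$. We may therefore fix $J$ so that
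\begin{equation}
W=(2\pi)^e\tilde D(a,n_0,\dots,n_m)+O(1/h)\qquad\text{whenever }F(h)\le2. \label{Eq:W}
\end{equation}

Let $a\notin E$ and $h\ge C_1a$, with $C_1$ large. If $F>2$, then $\Phi>1$. If $F\le2$, then the value of $\tilde D$ in (\ref{Eq:W}) is a nonzero integer, so $|W|\ge6$ and again $\Phi>1$.

Now let $D(a,y)=0$. For a large integer $n_0$, define $n_j=n_{j-1}^2+y_j$ and $h=n_m^{1/2^m}$. Then $h\to\infty$ as $n_0\to\infty$. The numbers $\xi_j=h^{2^j}-n_j$ satisfy
\[
\xi_m=0,\qquad \xi_{j-1}=\frac{\xi_j+y_j}{h^{2^{j-1}}+n_{j-1}} .
\]
Hence all $h\xi_j$ stay bounded, and $F(h)\to0$. By (\ref{Eq:W}), also $W\to0$. So $\Phi\to-1$ along this sequence. At half-integers, on the other hand, $\Phi\ge h-1$. The intermediate value theorem gives arbitrarily large zeros.
\end{proof}

\section{Construction of the vector field\label{Sec:Construction}}

Let $\Phi$ be given by Proposition \ref{Prop:Phi}. Choose a monomial $B(h)$, with a positive integer coefficient, such that $B\ge\Phi$ for $h\ge a$. Expand $\Phi-B\in\mathcal{R}$, and replace each term $(r,g)$ of the expansion by the two terms $(r/2,g)$ and $(-r/2,-g)$. This gives pairs $(r_l,g_l)$, $1\le l\le l_0$, such that
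\begin{equation}
\sum_{l=1}^{l_0}r_l\sin(\psi+\pi g_l)=(\Phi-B)\cos\psi\qquad\text{for all }\psi. \label{Eq:sum}
\end{equation}
We now fix several integers, in this order.
\begin{itemize}
\item Choose $M\ge1$ and $C_2$ such that $1+\sum_l|r_l|\le C_2(ah)^M$ for all $a,h\ge1$.
\item Choose $b\ge2M$ such that $r_l$, $g_l$, $B$, $\Phi$ and their first derivatives are $O(h^b)$ for $h\ge a$.
\item Put $L=3b+1$ and $N=4L+4$.
\item Let $\Lambda>\max(C_1,C_2,2)$ be a large integer, to be chosen last. No implied constant below depends on $\Lambda$.
\end{itemize}
To control small values of the register we use the function
\[
\eta=\frac{(\Lambda a)^{2M+1}}{h}.
\]
If $1\le h\le\Lambda a$, then $C_2(ah)^M\le C_2\Lambda^{-M}(\Lambda a)^{2M}<\eta$. Thus
\begin{equation}
\eta>1+\sum_l|r_l|\quad\text{for }1\le h\le\Lambda a,\qquad\quad \eta,\,|\eta'|\le h^b\quad\text{for }h\ge\Lambda a. \label{Eq:eta}
\end{equation}
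For fixed $a$ we also have $\eta\to0$ as $h\to\infty$.

A \emph{stage} is a pair $(p,q)$ of functions of $(h,\varphi)$, which will drive the register and the dial respectively. We use the following list of stages:
\begin{enumerate}
\item the \emph{twist} $(0,\ h^{L+2})$;
\item the \emph{kick} $\big(h^{-L}(\eta+\frac12\sin\varphi),\ 0\big)$;
\item the \emph{reset} $(0,\ -h\sin\varphi)$;
\item the kick $\big(h^{-L}(\eta+B),\ 0\big)$;
\item for $l=1,\dots,l_0$ in turn, the twist $(0,g_l)$, the kick $\big(h^{-L}(\eta+r_l\sin\varphi),\ 0\big)$ and the twist $(0,-g_l)$.
\end{enumerate}
Number them $(p_j,q_j)$ in this order. Choose increasing angles $c_j\in(0,1)$ with rational sine and cosine, and write $k_j$ for the pulse $k_{c_j}$ with exponent $N$. Put
\[
\alpha=\sum_j\frac{k_j\,p_j}{2R^2},\qquad\beta=\sum_jk_j\,q_j-h^{-N}\sin\varphi .
\]
The Laurent polynomials in the stages have degree less than $N$ in $h$, so all $h^{-N}p_j$ and $h^{-N}q_j$ are regular. By Lemma \ref{Lem:pulse}, $\alpha$ and $\beta$ are regular. We let $X_a$ be the polynomial field obtained from them by Lemma \ref{Lem:regular}. Its components lie in $\mathbb{Z}[a,x_1,x_2,x_3]$, and its orbits in $\Omega$ are the solutions of
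\begin{equation}
\frac{dh}{dt}=\sum_jk_j\,p_j,\qquad\frac{d\varphi}{dt}=\sum_jk_j\,q_j-h^{-N}\sin\varphi . \label{Eq:main}
\end{equation}

\begin{lemma}\label{Lem:core}
We have $dh/dt>0$ for $1<h\le\Lambda a$. The field $X_a$ has exactly four equilibria. They lie on $\Gamma$, they are hyperbolic, and $(0,1,0)$ is a source. No other point of $Z\cup\Gamma$ is recurrent.
\end{lemma}

\begin{proof}
By (\ref{Eq:eta}), every kick has $p_j>0$ for $1\le h\le\Lambda a$. Hence $\alpha>0$ in this region, which includes $\Gamma$, and the first assertion follows.

There are no equilibria in $\Omega$, because $t$ increases there. The axis $Z$ is invariant, and $x_3'>0$ on it. Near $\Gamma$ the field is a positive multiple of
\[
v'=z+\alpha v,\qquad z'=-v+\alpha z,\qquad\varphi'=\beta .
\]
On $\Gamma$ the pulses vanish and $h=1$, so $\beta=-\sin\varphi$. Hence $\Gamma$ consists of the four equilibria $\theta\in\frac\pi2\mathbb{Z}$ and four arcs joining them. At an equilibrium the linearization is block triangular, with eigenvalues $\alpha\pm i$ and $-\cos\varphi=\pm1$. At $(0,1,0)$ we have $\varphi=\pi$, so all of them have positive real part.
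\end{proof}

\section{Computing the Poincar\'e map\label{Sec:Poincare}}

The system (\ref{Eq:main}) is $\pi$-periodic in $t$. By Lemma \ref{Lem:core}, the region $h\ge\Lambda a$ is forward invariant. Let $\mathcal{P}$ be the map from $t=0$ to $t=\pi$ on this part of the $(h,\varphi)$-cylinder.

Partition $[0,\pi]$ into consecutive intervals $I_j$, with $c_j$ in the interior of $I_j$. The next lemma says that the stages act one at a time.

\begin{lemma}\label{Lem:stages}
Let $\Lambda$ be large, and consider a solution with $h(0)\ge\Lambda a$. It exists on $[0,\pi]$, where $h$ varies by $O(h^{b-L})$. If $(h,\varphi)$ is its value at the beginning of $I_j$, then its value at the end of $I_j$ is:
\begin{enumerate}
\item[(a)] $(h,\ \varphi+\pi q_j(h))+O(h^{-2L})$, for a twist;
\item[(b)] $(h+\pi p_j(h,\varphi)+O(h^{2b-2L}),\ \varphi+O(h^{-2L}))$, for a kick;
\item[(c)] $(h+O(h^{-2L}),\ \psi)$ for some $\psi$, for the reset. If $\varphi$ is at distance at least $1$ from $\pi+2\pi\mathbb{Z}$, then $\psi=O(h^{-2L})$ modulo $2\pi$.
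\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{Eq:eta}) and the choice of $b$, the $p_j$ and their first derivatives are $O(h^{b-L})$. The $q_j$ and their first derivatives are $O(h^{L+2})$. By Lemma \ref{Lem:pulse}(a) and (c), each pulse has bounded integral along the solution as long as $h$ stays within $1$ of $h(0)$. So $h$ varies by $O(h^{b-L})$, which is less than $1$, and the solution exists on $[0,\pi]$.

On $I_j$ all the pulses other than $k_j$ are $O(h^{-N})$, by Lemma \ref{Lem:pulse}(b). Since $N=4L+4$, the system there is
\begin{equation}
\frac{d}{dt}(h,\varphi)=k_j\,(p_j,q_j)+O(h^{-3L-2}). \label{Eq:onestage}
\end{equation}
If $h$ varies by at most $\varepsilon$ on $I_j$, then Lemma \ref{Lem:pulse} gives
\begin{equation}
\int_{I_j}k_j\,dt=\pi+O(\varepsilon/h)+O(h^{-N}). \label{Eq:mass}
\end{equation}

For a twist, $h$ varies by $O(h^{-3L-2})$, so $q_j$ varies by $O(h^{-2L})$. Then (\ref{Eq:onestage}) and (\ref{Eq:mass}) give (a).

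For a kick, $\varphi$ varies by $O(h^{-3L-2})$ and $h$ by $O(h^{b-L})$. So $p_j$ varies by $O(h^{2b-2L})$, which gives (b).

For the reset, $h$ varies by $O(h^{-3L-2})$. Lemma \ref{Lem:reset} applies with $A=hk_j$, whose integral is at least $h$, and gives (c).
\end{proof}

\begin{proposition}\label{Prop:Poincare}
Let $\Lambda$ be large, $h\ge\Lambda a$ and $(\tilde h,\tilde\varphi)=\mathcal{P}(h,\varphi)$. Let $\psi$ be the position of the dial at the end of the reset. Then $\tilde\varphi=\psi+O(1/h)$ and
\begin{equation}
\frac{\tilde h-h}{\pi h^{-L}}=\Phi+\tfrac12\sin(\varphi+\pi h^{L+2})+(B-\Phi)(1-\cos\psi)+(l_0+2)\eta+O(1/h). \label{Eq:return}
\end{equation}
If $\varphi+\pi h^{L+2}$ is within distance $2$ of $2\pi\mathbb{Z}$, then $\psi=O(h^{-2L})$ modulo $2\pi$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{Lem:stages} to the stages in turn. The first twist moves the dial to $\varphi+\pi h^{L+2}+O(h^{-2L})$. The first kick adds
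\[
\pi h^{-L}\big(\eta+\tfrac12\sin(\varphi+\pi h^{L+2})+O(h^{2b-L})\big)
\]
to the register, and moves the dial by $O(h^{-2L})$. Since $\pi-2>1$, part (c) of the lemma gives the last assertion.

After the reset the register always equals $h+O(h^{b-L})$. The functions $r_l,g_l,B,\eta$ may therefore be evaluated at the initial value $h$, with an error $O(h^{2b-L})$. The kick involving $B$ adds $\pi h^{-L}(\eta+B+O(h^{2b-L}))$.

During the kick involving $r_l$ the dial is at $\psi+\pi g_l(h)+O(h^{2b-L})$, and the following twist returns it to $\psi+O(h^{2b-L})$. So this kick adds
\[
\pi h^{-L}\big(\eta+r_l\sin(\psi+\pi g_l)+O(h^{3b-L})\big).
\]
The twists and the reset add only $O(h^{-2L})$ to the register. Now sum all the contributions and use (\ref{Eq:sum}), the identity
\[
B+(\Phi-B)\cos\psi=\Phi+(B-\Phi)(1-\cos\psi),
\]
and $3b-L=-1$.
\end{proof}

We fix $\Lambda$ so large that Proposition \ref{Prop:Poincare} holds and the error term in (\ref{Eq:return}) is at most $1/6$ in absolute value. This choice does not depend on $a$.

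\section{Proof of Theorems A and B -- assembling the pieces\label{Sec:Final}}

The assertion about equilibria in Theorem A is part of Lemma \ref{Lem:core}.

\subsection{The case $a\notin E$}

For $h\ge\Lambda a$ we have $B\ge\Phi\ge1$ and $\eta>0$. Whatever the values of $\varphi$ and $\psi$, formula (\ref{Eq:return}) gives
\[
\tilde h-h\ge\pi h^{-L}\big(1-\tfrac12-\tfrac16\big)>h^{-L}.
\]
By Lemma \ref{Lem:core} and compactness, every orbit in $\Omega$ enters the region $h\ge\Lambda a$. The last inequality then forces $h\to\infty$ along the orbit. So no point of $\Omega$ is recurrent. Together with Lemma \ref{Lem:core}, this proves statement 1.

\subsection{The case $a\in E$}

Fix $a$, and let $H$ be a large zero of $\Phi(a,\cdot)$. Limits below are taken as $H\to\infty$. Let $n$ be an integer nearest to $H^{L+2}/2$. For $i=0,1$ put
\[
J_i=\{h>0:\ |h^{L+2}-2n-2i|\le\tfrac12\},\qquad D_i=J_i\times[-\tfrac1{10},\tfrac1{10}].
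\]
The intervals $J_0$ and $J_1$ are disjoint, and lie within distance $O(H^{-L-1})$ of $H$. In particular $\Phi=O(H^{b-L-1})$ on them.

On $D_0\cup D_1$ the angle $\varphi+\pi h^{L+2}$ is within $\pi/2+1/10<2$ of $2\pi\mathbb{Z}$. Hence $\psi=O(H^{-2L})$, and Proposition \ref{Prop:Poincare} gives
\[
\tilde h-h=\pi H^{-L}\big(\tfrac12\sin(\varphi+\pi h^{L+2})+o(1)\big),\qquad\tilde\varphi=o(1)\pmod{2\pi}.
\]
The sine equals $-\cos\varphi$ at the left end of $J_i$ and $\cos\varphi$ at the right end. So these ends are displaced by more than $H^{-L}$, to the left and to the right respectively. This is much larger than the diameter of $J_0\cup J_1$. For large $H$ and $i=0,1$ we conclude that:
\begin{itemize}
\item $\mathcal{P}(D_i)$ lies in the strip $|\varphi|<1/10$;
\item the left edge of $D_i$ is mapped to the left of $J_0\cup J_1$, and the right edge to the right of $J_0\cup J_1$.
\end{itemize}

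Let $(i_j)_{j\in\mathbb{Z}/r}$ be a periodic binary sequence. On the box $\prod_jD_{i_j}$, with coordinates $y_j=(h_j,\varphi_j)$, consider the continuous functions
\[
\tilde h(y_j)-h_{j+1}\qquad\text{and}\qquad\tilde\varphi(y_j)-\varphi_{j+1},
\]
where $\tilde\varphi$ is represented in $(-1/10,1/10)$. The first has opposite signs on the two faces on which $h_j$ is extremal. The second has opposite signs on the two faces on which $\varphi_{j+1}$ is extremal. By the Poincar\'e--Miranda theorem all these functions have a common zero. This zero is a periodic orbit of $\mathcal{P}$ with the prescribed itinerary.

Let $K$ be the compact set of points whose full $\mathcal{P}$-orbit stays in $D_0\cup D_1$. The itinerary map $K\to\{0,1\}^{\mathbb{Z}}$ is continuous and intertwines $\mathcal{P}$ with the shift. Its image is closed and contains all periodic sequences, so it is onto. Hence $\mathcal{P}|_K$ has entropy at least $\log2$.

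Cut off the right-hand side of (\ref{Eq:main}) outside a compact range of $h$ containing $[H-1,H+1]$. The resulting period map extends to a smooth diffeomorphism of the sphere which agrees with $\mathcal{P}$ near $K$. By Theorem \ref{Th:Katok}, $\mathcal{P}$ has infinitely many hyperbolic periodic orbits near $K$.

Finally, the section $\{t\in\pi\mathbb{Z}\}\subset\Omega$ is a fourfold cover of the $(h,\varphi)$-cylinder, and its first return map is a lift of $\mathcal{P}$. The orbits of $X_a$ through the points lying over $K$ therefore form a compact invariant set with positive entropy. The hyperbolic periodic orbits of $\mathcal{P}$ lift to infinitely many hyperbolic periodic orbits of $X_a$. This proves statement 2, and completes the proof of Theorem A.

\subsection{Passing to the unit ball}

The point $(0,1,0)$ is a hyperbolic source of $X_a$. So there are affine coordinates $y$, with rational coefficients and centered at this point, in which the field $\hat X_a$ satisfies
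\begin{equation}
\langle\hat X_a(y),y\rangle>0\qquad\text{for }0<|y|\le1. \label{Eq:source}
\end{equation}
Condition (\ref{Eq:source}) is decidable by Tarski's theorem, so such coordinates can be found from $a$ by exhaustive search.

Let $d\geq1$ bound the degrees of the fields $X_a$. Apply the inversion $x=y/|y|^2$ and multiply by $|x|^{2d}$. This gives the polynomial field
\[
Y_a(x)=|x|^{2d}\big(|x|^2\,\mathrm{Id}-2xx^{T}\big)\,\hat X_a\big(x/|x|^2\big)
\]
of degree at most $2d+2$, which we scale to have integer coefficients. By (\ref{Eq:source}) it points inwards on the unit sphere. Its equilibria in the ball are the origin and the images of the three other equilibria of $X_a$.

Every recurrent point of $Y_a$ other than the origin comes from a recurrent point of $X_a$, which gives statement 1. By (\ref{Eq:source}), a compact invariant set of $X_a$ which does not contain the source is disjoint from $\{|y|\le1\}$, as one sees at a point where $|y|$ is minimal. So the invariant set and the periodic orbits found above are carried into the unit ball. This gives statement 2 and proves Theorem B.

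\section{Connections with Hilbert's 16th problem\label{Sec:Hilbert}}

The algorithmic form of Hilbert's problem considered in \cite{GZ22} asks for a procedure which returns the number of periodic orbits of a polynomial system. Theorems A and B show that in dimension three no such procedure exists, even for exact input, fixed degree and a compact phase space. One cannot even tell whether the number is zero or infinite. In the plane, by contrast, the \'Ecalle--Ilyashenko theorem (see \cite{Ily02}) asserts that the number of limit cycles is always finite.

The two cases of Theorem A behave differently under perturbation. If $a\in E$, the hyperbolic periodic orbits which witness this persist under small changes of the coefficients. If $a\notin E$, the drift which excludes recurrence is weaker than $h^{-L}$ times a fixed power of $h$ and tends to zero at infinity. In Theorem B this degeneracy is carried by the equilibrium at the origin, near which the orbits pass closer and closer.

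The construction uses the third dimension in an essential way. Our periodic orbits turn around the axis an arbitrarily large number of times before they close up, although the degree is fixed. A periodic orbit of a planar field of degree $d$ cannot do this. It crosses a line at most $d+1$ times, because consecutive crossings along the line have opposite directions and are separated by a zero of the normal component of the field. An undecidability proof in the plane would thus need a different mechanism.

\section{Conclusion}

We have shown that the existence of a periodic orbit and the positivity of topological entropy are undecidable for integer polynomial vector fields of a fixed degree in $\mathbb{R}^3$, and also on the unit ball. We have also shown that one polynomial flow in $\mathbb{R}^3$ can simulate a universal machine.

Arnold's question about limit cycles in the plane remains open. Our constructions also leave open the Lyapunov stability of an equilibrium in dimension three, since the orbits which perform the computation do not stay near a point. Finally, the degrees we obtain depend on a universal Diophantine equation or program and are very large. It would be interesting to know whether the existence of a periodic orbit is already undecidable for quadratic systems in $\mathbb{R}^3$.

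\end{document}
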